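\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\epsilon}

\title{Propagation of analyticity for the free-boundary Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free-boundary incompressible Euler equations without surface tension, with vorticity, in any space dimension. Under the Taylor sign condition, we prove that if the free surface and the velocity are initially analytic near a fluid particle, then they remain analytic near that particle. The solution only needs to be $C^2$ near the trajectory, and nothing is assumed elsewhere. The same holds for Gevrey and $C^\infty$ regularity. In particular, a liquid drop with analytic data of any size stays analytic throughout its Sobolev lifespan.
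\end{abstract}

\maketitle

\section{Introduction}

This paper addresses the persistence of analyticity for an ideal fluid with a free surface. The fluid occupies a domain $\Omega(t)\subset\R^d$, where $d\geq2$, and lies on one side of a hypersurface $\Gamma(t)$, which is a relatively open part of $\p\Omega(t)$ and moves with the fluid. The velocity and the pressure satisfy
\begin{equation}\label{euler}
\begin{aligned}
\p_tu+u\cdot\na u+\na p&=g &&\text{in }\Omega(t),\\
\na\cdot u&=0 &&\text{in }\Omega(t),\\
p&=0 &&\text{on }\Gamma(t),
\end{aligned}
\end{equation}
where $g\in\R^d$ is constant. The system describes gravity water waves and liquid drops. It is well-posed in Sobolev spaces under the Taylor sign condition
\begin{equation}\label{taylor}
a:=-\mathsf n\cdot\na p\geq c>0\qquad\text{on }\Gamma(t),
\end{equation}
where $\mathsf n$ is the outward unit normal; see \cite{W1,W2,CL,L,CS,IPTT}.

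Without a free surface, it is classical that analyticity lasts as long as smoothness does. This is due to Bardos and Benachour \cite{BB}. Alinhac and M\'etivier \cite{AM2} proved the local form of the statement, namely that interior analyticity propagates along particle trajectories, and Le~Bail \cite{LB} extended it up to a rigid wall. Gevrey classes and bounds on the radius were treated by Kukavica and Vicol \cite{KV}; see \cite{KLS,IKS} for recent developments. There are analogous results for hyperbolic systems \cite{AM1} and for uniformly stable shocks \cite{G}.

For water waves, analytic solutions have long been constructed by Cauchy--Kowalevski arguments; see, for example, \cite{KN,CCFGG}. The resulting time of existence depends on the analytic norm of the data and shrinks with the initial radius. The result closest to ours is due to Alazard, Burq, and Zuily \cite{ABZ}. They showed that periodic irrotational waves over a flat bottom, with data of small size $\varepsilon$ in an analytic norm, remain analytic for a time of order $1/\varepsilon$, with a linearly decreasing radius. These results leave open whether analyticity can be lost while the solution is still smooth. To our knowledge, this was not known even for two-dimensional irrotational waves with globally analytic data.

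We show that no such loss occurs, and we do so in the local form of \cite{AM2,LB}. For $s\in[1,\infty)$, let $\GG^s$ be the Gevrey class of order $s$, so that $\GG^1$ is the analytic class, and set $\GG^\infty:=C^\infty$. We call $x\in\Omega(t)\cup\Gamma(t)$ a \emph{$\GG^s$ point at time $t$} if, near $x$, the surface $\Gamma(t)$ is of class $\GG^s$ (or empty) and $u(t)$ is of class $\GG^s$ up to $\Gamma(t)$. We denote by $\eta$ the flow map, given by $\p_t\eta=u(t,\eta)$ and $\eta(0,x)=x$.

\begin{definition}\label{D}
Let $x_0\in\Omega(0)\cup\Gamma(0)$ and $T>0$. A solution of \eqref{euler} is \emph{classical near the trajectory of $x_0$ on $[0,T]$} if $x_0$ has a relatively open neighborhood $O$ in $\Omega(0)\cup\Gamma(0)$ such that:

(i) for $t\in[0,T]$, the map $\eta(t)$ is a diffeomorphism of $O$ onto a relatively open subset of $\Omega(t)\cup\Gamma(t)$, and $\eta(t,x)\in\Gamma(t)$ exactly when $x\in\Gamma(0)$;

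(ii) $\eta$, $u\circ\eta$, $p\circ\eta$, and their spatial derivatives of order at most two are continuous on $[0,T]\times O$;

(iii) on $[0,T]\times(O\cap\Gamma(0))$, the function $a\circ\eta$ has a positive lower bound and is uniformly Lipschitz in $t$.
\end{definition}

Our main result is the following.

\begin{theorem}[Propagation of local analyticity]\label{T01}
Let $d\geq2$ and $s\in[1,\infty]$, and consider a solution of \eqref{euler} which is classical near the trajectory of $x_0$ on $[0,T]$. Then, for every $t\in[0,T]$, the point $\eta(t,x_0)$ is a $\GG^s$ point at time $t$ if and only if $x_0$ is a $\GG^s$ point at time $0$. If this is the case and $s<\infty$, then there exist a neighborhood $O'\subset O$ of $x_0$ and $C>0$ such that
\begin{equation}\label{main}
\sup_{[0,T]\times O'}\bigl|\p_x^\alpha(\eta,\,u\circ\eta,\,p\circ\eta)\bigr|\leq C^{|\alpha|+1}|\alpha|!^{\,s}\qquad\text{for all }\alpha\in\mathbb N_0^d .
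\end{equation}
\end{theorem}

Thus the analytic, Gevrey, and $C^\infty$ singular supports move with the fluid. There is no restriction on $T$ or on the size of the solution. Away from the trajectory, there may be rough or moving walls, contact lines, or point vortices. For example, a wave generated from rest by a motion of the bottom has an analytic surface for as long as it is classical near that surface. For small forcing through a flat bottom and times of order $1/\varepsilon$, this was shown in \cite{ABZ}. Theorem~\ref{T01} also applies to the small global irrotational waves of \cite{GMS,W3,IP,AD}, which have high Sobolev regularity and satisfy \eqref{taylor}. If their data are analytic, then they are analytic for all time, and no analytic norm has to be small.

Combining Theorem~\ref{T01} with the Sobolev theory of Ifrim, Pineau, Tataru, and Taylor \cite{IPTT}, we obtain the free-boundary counterpart of the Bardos--Benachour theorem.

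\begin{theorem}[Persistence on the Sobolev lifespan]\label{T02}
Let $d\geq2$, $s\in[1,\infty)$, and $\sigma>d/2+1$. Let $\Omega(0)$ be a bounded connected domain whose boundary $\Gamma(0)$ is of class $\GG^s$, and let $u_0\in\GG^s(\overline{\Omega(0)})$ be divergence-free and such that \eqref{taylor} holds initially. Let $[0,T_*)$ be the maximal interval of existence of the $H^\sigma$ solution satisfying the Taylor sign condition. Then $\Gamma(t)$, $u(t)$, and $p(t)$ are of class $\GG^s$ for all $t<T_*$. Moreover, for every $T<T_*$, the bound \eqref{main} holds with $O'=\overline{\Omega(0)}$.
\end{theorem}

To see the difficulty, apply $n$ tangential derivatives to the equations in Lagrangian coordinates, and localize the energy estimate with a cutoff $\chi$. Denoting by $V$ and $\pi$ the suitably corrected derivatives of the velocity and the pressure, we encounter the flux
\begin{equation}\label{flux}
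\int\chi\,\pi\,V\cdot\na\chi .
\end{equation}
It is of top order and has no sign. No boundary condition is available where $\chi$ varies, and analytic bounds require $|\na\chi|$ to be of size $n$. Moreover, the pressure is nonlocal, so there is no finite domain of dependence.

We work on cubes $Q_\rho$ which shrink in time, and we use the norms
\begin{equation}\label{norm}
[f]_\nu:=\sup_{(t,\rho)\in\DD}\tau(t,\rho)^\nu\|f(t)\|_{L^2(Q_\rho)},\qquad
\tau:=e^{-Mt}\delta,\qquad \delta(t,\rho):=1-\frac{t}{4T}-\rho,
\end{equation}
where $\DD:=\{0\leq t\leq T,\ \rho\geq1/2,\ \delta>0\}$, $M\geq1$, and $\nu$ is comparable to $n$. The decay of $\delta$ compensates for $\na\chi$, and \eqref{flux} contributes $C_T[\pi]_\nu[V]_\nu$. The constant $C_T$ is not small. However, at top order the pressure is controlled by the \emph{position} of the particles rather than by their velocity. The position is a time integral of the velocity, so it gains a factor $1/M$. Hence the flux can be absorbed however slowly the cubes shrink, which is the reason why singularities cannot move relative to the fluid.

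Several of our tools are known. We absorb a flux by the decay of the radius, and give normal derivatives a small weight, as in Kukavica, O\.za\'nski, and Sammartino \cite{KOS}. Induction on nested domains goes back to Morrey and Nirenberg \cite{MN}; for nonlinear evolution equations, see \cite{AM1,AM2}. The quantities $V$ and $\pi$ are Alinhac's good unknowns \cite{Al}, and our energy is a localized form of the usual one \cite{CL,L,IPTT}. The passage from $C^2$ to $C^\infty$ uses an elementary version of Bony's paralinearization \cite{B}.

We note some limits of the results. They concern spatial regularity only. Analyticity in time fails under our hypotheses, as one sees by giving a flat layer of fluid a nonanalytic normal acceleration. We do not estimate the rate of decay of the radius, so we do not recover the rate in \cite{ABZ}. Surface tension is not covered; in that case singularities travel at infinite speed, see \cite{Z}. Finally, angled crests, at which $a$ vanishes, lie outside Definition~\ref{D}. They are known to move with the fluid in two-dimensional irrotational flows \cite{A}.

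In Section~\ref{sec2}, we prove \eqref{main} for solutions which are smooth in space. We remove this assumption in Section~\ref{sec3}, and we prove Theorem~\ref{T02} in Section~\ref{sec4}.

\section{The case of a smooth solution}\label{sec2}

\subsection{The Lagrangian setting}\label{sec21}

Let $x_0$ be a $\GG^s$ point at time $0$, and assume that $x_0=0$. If $x_0\in\Gamma(0)$, then, after a rotation, $\Omega(0)=\{x_d>\phi(x')\}$ near $0$, with $\phi\in\GG^s$. We set
\[
X_0(y):=(y',y_d+\phi(y')),\qquad Q_\rho:=(-\rho,\rho)^{d-1}\times(0,\rho),\qquad\Sigma_\rho:=(-\rho,\rho)^{d-1}\times\{0\}.
\]
If $x_0\in\Omega(0)$, we set $X_0(y):=y$, $Q_\rho:=(-\rho,\rho)^d$, and $\Sigma_\rho:=\emptyset$. The two cases are treated together. The system \eqref{euler} is invariant under the dilations $(x,u,p,g)\mapsto(\ell x,\ell u,\ell^2p,\ell g)$. We may thus assume that $X_0(\overline{Q_2})\subset O$ and that $X_0$ and $u(0)\circ X_0$ belong to $\GG^s(\overline{Q_2})$. Define
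\[
X:=\eta(t,X_0)-\tfrac12gt^2,\qquad v:=\p_tX,\qquad q:=p(t,\eta(t,X_0)),\qquad U:=(X,v,q),\qquad Z:=DU .
\]
Here $D=(\p_1,\dots,\p_d)$ is the gradient in $y$, and we write $D'=(\p_1,\dots,\p_{d-1})$. A multi-index $\alpha$ is called tangential if $\alpha_d=0$. By assumption, $U\in C([0,T];C^2(\overline{Q_2}))$.

Let $A=(A^j_i)$ be the adjugate of $DX$. It is a polynomial in $DX$, it equals $(DX)^{-1}$ since $\det DX=1$, and it satisfies the Piola identity $\p_jA^j_i=0$. From here on, $\na_i:=A^j_i\p_j$ denotes the Eulerian derivative. The operators $\na_i$ commute with each other, and
\begin{equation}\label{At}
\p_tA^j_i=-A^j_l\na_iv^l .
\end{equation}
The matrix $G^{jl}:=A^j_iA^l_i$ is uniformly positive definite. We introduce the following homogeneous polynomials in $Z$, with degrees between $2$ and $2d$:
\begin{gather*}
P_0:=\det DX,\qquad P_1:=\na q,\qquad P_2:=\na\cdot v,\qquad P_3^{jl}:=\p_jv\cdot\p_lX-\p_lv\cdot\p_jX,\\
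P_4^j:=G^{jl}\p_lq,\qquad P_5:=\na_iv^l\,\na_lv^i,\qquad P:=(P_0,\dots,P_5).
\end{gather*}
Then
\begin{equation}\label{sys}
\begin{gathered}
\p_tX=v,\qquad P_0(Z)=1,\qquad\p_tv+P_1(Z)=0,\qquad P_2(Z)=0,\\
P_3(Z)=\omega,\qquad\p_jP_4^j(Z)+P_5(Z)=0,
\end{gathered}
\end{equation}
where $\omega:=P_3(Z(0))\in\GG^s(\overline{Q_2})$. The fifth equation is the Cauchy invariance, which follows by taking the curl of $\p_t(v\cdot\p_lX)=\p_l(|v|^2/2-q)$. The last one is obtained by differentiating $\na\cdot v=0$ in time.

On $\Sigma_2$, the vector $N_i:=-A^d_i$ is a positive multiple of $\mathsf n$. With $b:=\p_dq$, we have $\na q=-bN$ and $a=b|N|$ there. Therefore,
\begin{equation}\label{bc}
q=0,\qquad b\geq c>0,\qquad|\p_tb|\leq C\qquad\text{on }[0,T]\times\Sigma_2 .
\end{equation}
The goal of this section is the following statement.

\begin{prop}[From smoothness to analyticity]\label{P01}
Let $s<\infty$, and suppose that all spatial derivatives of $U$ are continuous on $[0,T]\times\overline{Q_1}$. Then there is $C>0$ such that $|\p^\alpha U|\leq C^{|\alpha|+1}|\alpha|!^{\,s}$ on $[0,T]\times Q_{1/2}$ for all $\alpha$.
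\end{prop}

\subsection{A priori estimates for the linearized system}\label{sec22}

In this subsection, we only use the $C^2$ regularity of $U$. The implicit constants depend on $d$, $T$, the $C^2$ bound of $U$, and the constants in \eqref{bc}, but not on $M\geq1$ or $\nu\geq1$. We write $\|\cdot\|_\rho:=\|\cdot\|_{L^2(Q_\rho)}$.

We begin with elementary properties of the norms \eqref{norm}. Let $(t,\rho)\in\DD$ and $0<\mu\leq\delta(t,\rho)/(2\nu)$. Since $\delta$ decreases in time and $(1-1/(2\nu))^\nu\geq1/2$, we have
\begin{equation}\label{n1}
\|f(t')\|_{\rho+\mu}\leq2\tau(t',\rho)^{-\nu'}[f]_{\nu'}\qquad\text{for }0\leq t'\leq t\text{ and }0\leq\nu'\leq\nu .
\end{equation}
Integrating one of the two factors of $\tau$ and using the monotonicity of the other, we get
\begin{equation}\label{n2}
\int_0^t\tau(t',\rho)^{-\nu}\,dt'\leq\frac{\tau(t,\rho)^{-\nu}}{M\nu},\qquad
\int_0^t\tau(t',\rho)^{-2\nu}\,dt'\leq\frac{4T\delta(t,\rho)}{\nu}\,\tau(t,\rho)^{-2\nu}.
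\end{equation}
In particular,
\begin{equation}\label{n3}
[f]_\nu\leq\|f(0)\|_1+\frac1{M\nu}[\p_tf]_\nu .
\end{equation}
Given $\rho$ and $\mu$, we denote by $\chi=\chi(y)\in[0,1]$ a smooth cutoff which equals $1$ on $[-\rho,\rho]^d$, is supported in $(-\rho-\mu,\rho+\mu)^d$, and satisfies $|D\chi|\lec1/\mu$.

Let $W=(\xi,w,\theta)\in C([0,T];C^2(\overline{Q_1}))$ solve the linearization of \eqref{sys},
\begin{equation}\label{lin}
\begin{gathered}
\p_t\xi=w,\qquad P_0'(Z)DW=R_0,\qquad\p_tw+P_1'(Z)DW=R_1,\qquad P_2'(Z)DW=R_2,\\
P_3'(Z)DW=R_3,\qquad\p_j\bigl((P_4^j)'(Z)DW-R_4^j\bigr)+P_5'(Z)DW=R_5,
\end{gathered}
\end{equation}
where $R=(R_0,\dots,R_5)$ is continuous on $[0,T]\times\overline{Q_1}$.

\begin{lemma}[Energy estimate]\label{L_en}
If $\theta=0$ on $\Sigma_1$, then
\[
[w]_\nu\lec\|(\xi,w)(0)\|_{L^\infty(Q_1)}+[\xi]_\nu+[\theta]_\nu+\frac1{M\nu}[R]_\nu .
\]
\end{lemma}

\begin{proof}
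Set $V:=w-\xi\cdot\na v$, $\pi:=\theta-\xi\cdot\na q$, and $h:=\xi\cdot N$. The variation of $A^j_i$ in the direction $D\xi$ is $(\na\cdot\xi)A^j_i-A^j_l\na_i\xi^l$. Hence the second, third, and fourth equations in \eqref{lin} read
\[
\na\cdot\xi=R_0,\qquad\p_tw+\na\pi+\xi\cdot\na\na q=R_1-R_0\na q,\qquad\na\cdot w-\na_i\xi^l\na_lv^i=R_2 .
\]
By \eqref{At}, we have $\p_t\na_lv=-\na_l\na q-\na_lv^i\na_iv$. Using also $\na\cdot v=0$, we obtain
\begin{equation}\label{good}
\p_tV+V\cdot\na v+\na\pi=R_1-R_0\na q,\qquad\na\cdot V=R_2 .
\end{equation}
On $\Sigma_1$, we have $\theta=0$, $\na q=-bN$, and $\p_tN_i=-N_l\na_iv^l$, and thus
\begin{equation}\label{goodbc}
\pi=bh,\qquad\p_th=V\cdot N .
\end{equation}
Fix $(t,\rho)\in\DD$, let $\mu:=\delta(t,\rho)/(2\nu)$, and consider on $[0,t]$ the energy
\[
E:=\int_{Q_1}\chi^2|V|^2\,dy+\int_{\Sigma_1}\chi^2bh^2\,dy' .
\]
We test \eqref{good} with $\chi^2V$ and integrate by parts using the Piola identity. By \eqref{goodbc}, the boundary term $\int_{\Sigma_1}\chi^2\pi V\cdot N$ equals $\int_{\Sigma_1}\chi^2bh\,\p_th$. Therefore,
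\begin{align*}
\frac12E'&=\int_{Q_1}\chi^2\bigl(V\cdot(R_1-R_0\na q-V\cdot\na v)+\pi R_2\bigr)+2\int_{Q_1}\chi\pi V\cdot\na\chi+\frac12\int_{\Sigma_1}\chi^2h^2\,\p_tb\\
&\lec E+\bigl(\|V\|_{\rho+\mu}+\|\pi\|_{\rho+\mu}\bigr)\|R\|_{\rho+\mu}+\mu^{-1}\|\pi\|_{\rho+\mu}\|V\|_{\rho+\mu},
\end{align*}
where we used \eqref{bc}. We apply Gronwall's inequality and \eqref{n1}. For the terms with $R$, we use the first inequality in \eqref{n2}, with $2\nu$ in place of $\nu$. For the last term, we use the second inequality, which cancels $\mu^{-1}$. With $I:=\|(\xi,w)(0)\|_{L^\infty(Q_1)}$, this gives
\[
\tau(t,\rho)^{2\nu}\|V(t)\|_\rho^2\lec I^2+\frac1{M\nu}\bigl([V]_\nu+[\pi]_\nu\bigr)[R]_\nu+[\pi]_\nu[V]_\nu .
\]
Taking the supremum over $\DD$, we get $[V]_\nu\lec I+[\pi]_\nu+(M\nu)^{-1}[R]_\nu$. The lemma follows, since $|w|\lec|V|+|\xi|$ and $|\pi|\lec|\theta|+|\xi|$.
\end{proof}

In the next estimate, it is essential that the velocity appears with a small coefficient.

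\begin{lemma}[Pressure estimate]\label{L_pr}
If $\theta=0$ on $\Sigma_1$, then
\[
[D\theta]_\nu\lec[D\xi]_\nu+\frac1{M\nu}[Dw]_\nu+M\nu[\theta]_{\nu-1}+[R]_\nu .
\]
\end{lemma}

\begin{proof}
The last equation in \eqref{lin} has the form $\p_j(G^{jl}\p_l\theta+f^j)=f^0$, where $|f^j|\lec|D\xi|+|R|$ for $j\geq1$ and $|f^0|\lec|D\xi|+|Dw|+|R|$. Fix $(t,\rho)\in\DD$, let $\mu:=\delta(t,\rho)/(2M\nu)$, and test with $\chi^2\theta$, which vanishes on $\p Q_1$. Using the ellipticity of $G$, Young's inequality, and $|Dw||\theta|\leq\mu^2|Dw|^2+\mu^{-2}|\theta|^2$, we obtain
\[
\|D\theta\|_\rho\lec\|D\xi\|_{\rho+\mu}+\mu\|Dw\|_{\rho+\mu}+\mu^{-1}\|\theta\|_{\rho+\mu}+\|R\|_{\rho+\mu}.
\]
Now multiply by $\tau^\nu$, and use \eqref{n1}, $\mu\leq(M\nu)^{-1}$, and $\tau/\mu\leq2M\nu$.
\end{proof}

\begin{lemma}[Normal derivative of the velocity]\label{L_no}
With no boundary condition on $\theta$, we have the pointwise bound
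\[
|\p_dw|\lec|D'w|+|D\xi|+|R| .
\]
\end{lemma}

\begin{proof}
The fourth and fifth equations in \eqref{lin} bound $A^d_i\p_dw^i$ and $\p_lX\cdot\p_dw$, for $l<d$, by the right-hand side. The vector $A^d=(A^d_i)_i$ is nonzero and orthogonal to $\p_1X,\dots,\p_{d-1}X$. Hence these $d$ vectors form a basis, uniformly on $[0,T]\times\overline{Q_1}$.
\end{proof}

\subsection{Product estimate}

We now assume the hypotheses of Proposition~\ref{P01}. For $\alpha\neq0$, the function $W=\p^\alpha U$ solves \eqref{lin} with
\begin{equation}\label{Ra}
R=R^\alpha:=P'(Z)\p^\alpha Z-\p^\alpha\bigl(P(Z)\bigr)+(0,0,0,\p^\alpha\omega,0,0).
\end{equation}
If $\alpha$ is tangential, then $\p^\alpha q=0$ on $\Sigma_1$. For $\eps\in(0,1]$, we write $\p_\eps^\alpha:=\eps^{\alpha_d}\p^\alpha$ and $R_\eps^\alpha:=\eps^{\alpha_d}R^\alpha$.

We first choose $\eps$. If $\gamma=\beta+e_d$ with $\beta\neq0$, then Lemma~\ref{L_no} gives
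\begin{equation}\label{redv}
|\p_\eps^\gamma v|\leq C_0\eps\sum_{j<d}|\p_\eps^{\beta+e_j}v|+C_0\sum_j|\p_\eps^{\beta+e_j}X|+C_0|R_\eps^\beta| .
\end{equation}
If $\gamma=\beta+2e_d$, we apply $\p^\beta$ to the last equation in \eqref{sys}, express $\p^{\beta+e_j}(P_4^j(Z))$ by \eqref{Ra}, and solve for $G^{dd}\p^\gamma q$. This gives
\begin{equation}\label{redq}
|\p_\eps^\gamma q|\leq C_0\eps\!\!\sum_{(j,l)\neq(d,d)}\!\!|\p_\eps^{\beta+e_j+e_l}q|+C_0\sum_{j,l}|\p_\eps^{\beta+e_j+e_l}X|+C_0\sum_j|R_\eps^{\beta+e_j}|+C_0|\p_\eps^\beta(P_5(Z))| .
\end{equation}
The constant $C_0\geq1$ is independent of $\eps$ and $\gamma$, and we fix $\eps:=1/(2d^2C_0)$.

Next, let $r:=d+2$, $n_0:=2dr$, and $L\geq1$. For $j\geq0$, set
\[
m_j:=\frac{j!}{(j+1)^r},\qquad\vartheta_j=\vartheta_j(t,\rho):=\Bigl(\frac L{\tau(t,\rho)}\Bigr)^jj!^{\,s-1},
\]
and let $\vartheta_j:=1$ for $j<0$. The sequence $\vartheta_j$ is nondecreasing, and
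\begin{equation}\label{theta}
\vartheta_i\vartheta_j\leq\vartheta_{i+j},\qquad\vartheta_j\leq L^{-1}\vartheta_{j+1}\qquad\text{for }i,j\geq0 .
\end{equation}
We shall prove, by induction on $n$, that
\begin{equation}\tag{$\mathrm H_n$}
\|\p_\eps^\beta Z(t)\|_\rho\leq Km_{|\beta|}\,\vartheta_{|\beta|-r}\qquad\text{for }|\beta|\leq n\text{ and }(t,\rho)\in\DD .
\end{equation}
Since $\vartheta_j\geq1$, we may fix $K\geq1$ so that $(\mathrm H_{n_0})$ holds for all $M,L\geq1$. In the rest of this section, the implicit constants may also depend on $\eps$ and $K$, but not on $n$, $M$, or $L$.

\begin{lemma}[Product estimate]\label{L_prod}
Let $n>n_0$ and $n-1\leq|\alpha|\leq n+1$, and assume $(\mathrm H_{n-1})$. Let $S_\alpha$ be the sum of those terms in the Leibniz expansion of $\p_\eps^\alpha(P(Z))$ in which every factor $Z$ receives at most $n-1$ derivatives. Then
\[
\|S_\alpha(t)\|_\rho\lec m_{|\alpha|}\,\vartheta_{n-1-r}\qquad\text{for }(t,\rho)\in\DD .
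\]
\end{lemma}

\begin{proof}
It suffices to consider a monomial of degree $\ell\leq2d$. Counted with multiplicity, there are $|\alpha|!/(j_1!\cdots j_\ell!)$ terms in which the factors receive $j_1,\dots,j_\ell$ derivatives. By symmetry, we may assume that $j_1$ is the largest index. Then $r\leq|\alpha|/(2d)\leq j_1\leq n-1$, while $j_i+d\leq(n+1)/2+d\leq n-1$ for $i\geq2$.

We estimate the first factor in $L^2$ and the others in $L^\infty$. The embedding $H^d(Q_\rho)\subset L^\infty(Q_\rho)$ is uniform in $\rho\in[1/2,1]$, so $(\mathrm H_{n-1})$ gives
\[
\|\p_\eps^\beta Z\|_{L^\infty(Q_\rho)}\lec\max_{0\leq i\leq d}m_{j+i}\,\vartheta_{j+i-r}\leq\frac{j!}{(j+1)^2}\,\vartheta_{j-2}\qquad\text{if }|\beta|=j\leq n-1-d .
\]
By \eqref{theta},
\[
\vartheta_{j_1-r}\prod_{i\geq2}\vartheta_{j_i-2}\leq\vartheta_J,\qquad\text{where }J:=j_1-r+\sum_{i\geq2}(j_i-2)_+ .
\]
If $j_i\leq2$ for all $i\geq2$, then $J=j_1-r$. Otherwise, $J\leq|\alpha|-2-r$. In both cases, $J\leq n-1-r$. Hence the sum of these terms is bounded by a constant multiple of
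\[
|\alpha|!\,\vartheta_{n-1-r}\sum_{\substack{j_1+\dots+j_\ell=|\alpha|\\ j_1\geq|\alpha|/(2d)}}\frac1{(j_1+1)^r}\prod_{i\geq2}\frac1{(j_i+1)^2}\lec m_{|\alpha|}\,\vartheta_{n-1-r}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{P01}}

Let $n>n_0$, and assume $(\mathrm H_{n-1})$. Set
\[
\nu:=n-r,\qquad B:=m_nL^\nu\nu!^{\,s-1}=\tau^\nu m_n\vartheta_\nu ,
\]
and note that $\nu-1\geq n/2$. We need to show that $[\p_\eps^\beta Z]_\nu\leq KB$ for $|\beta|=n$. For $f\in\{X,v,q\}$, let
\[
\NN_f:=\max_{|\gamma|=n+1}[\p_\eps^\gamma f]_\nu,\qquad\text{and let}\qquad\NN:=\NN_X+\NN_v+\NN_q .
\]
These quantities are finite because $U$ is smooth, and $[\p_\eps^\beta Z]_\nu\lec\NN$ for $|\beta|=n$.

\smallskip
\emph{The data and the remainders.} The derivatives of $X(0)$, $v(0)$, and $\omega$ of order at most $n+1$ are bounded on $Q_1$ by $C^{n}(n+1)!^{\,s}$. The ratio $(n+1)!^{\,s}/(m_n\nu!^{\,s-1})$ grows polynomially in $n$, and $L^{\nu-1}\geq L^{n/2}$. Hence there is $L_0$, independent of $n$ and $M$, such that
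\begin{equation}\label{data}
\|\p^\gamma(X(0),v(0),\omega)\|_{L^\infty(Q_1)}\leq B/L\qquad\text{for }|\gamma|\leq n+1\text{ and }L\geq L_0 .
\end{equation}
Assume $L\geq L_0$. If $|\beta|=n-1$, then $\p_\eps^\beta(P(Z))=S_\beta$. If $|\alpha|=n$, then $R_\eps^\alpha$ equals $-S_\alpha$ up to the term with $\omega$. By Lemma~\ref{L_prod} and \eqref{theta},
\begin{equation}\label{R1}
[\p_\eps^\beta(P(Z))]_\nu+[R_\eps^\alpha]_\nu\lec B/L\qquad\text{for }|\beta|=n-1\text{ and }|\alpha|=n .
\end{equation}
If $|\alpha|=n+1$, then $R_\eps^\alpha$ contains in addition $O(n)$ terms in which one factor receives $n$ derivatives and another receives one. Since $m_{n+1}\leq(n+1)m_n$, we get
\begin{equation}\label{R2}
[R_\eps^\alpha]_\nu\lec\nu\,(\NN+B/L)\qquad\text{for }|\alpha|=n+1 .
\end{equation}

\emph{The position.} By \eqref{n3} and \eqref{data},
\begin{equation}\label{NX}
\NN_X\lec\NN/M+B/L .
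\end{equation}

\emph{The pressure.} Let $|\gamma|=n+1$ with $\gamma_d\leq1$. Then $\gamma=\beta+e_j$ for some $j$ and some tangential $\beta$ with $|\beta|=n$. Since $\p^\beta q$ is a tangential derivative of order $n-1$ of a component of $Z$, the hypothesis $(\mathrm H_{n-1})$ gives
\[
\nu[\p^\beta q]_{\nu-1}\leq K\nu\,m_{n-1}L^{\nu-1}(\nu-1)!^{\,s-1}\lec B/L .
\]
We apply Lemma~\ref{L_pr} to $W=\p^\beta U$ and use \eqref{R1} and \eqref{NX}, obtaining $[\p^\gamma q]_\nu\lec\NN/M+MB/L$. If $\gamma_d\geq2$, then \eqref{redq}, \eqref{R1}, and the choice of $\eps$ give $[\p_\eps^\gamma q]_\nu\leq\NN_q/2+C(\NN_X+B/L)$. Therefore,
\begin{equation}\label{Nq}
\NN_q\lec\NN/M+MB/L .
\end{equation}

\emph{The velocity.} Let $|\gamma|=n+1$. If $\gamma$ is tangential, then Lemma~\ref{L_en} with $W=\p^\gamma U$, together with \eqref{data} and \eqref{R2}, gives
\[
[\p^\gamma v]_\nu\lec B/L+\NN_X+\NN_q+\NN/M .
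\]
If $\gamma_d\geq1$, then \eqref{redv} and \eqref{R1} give $[\p_\eps^\gamma v]_\nu\leq\NN_v/2+C(\NN_X+B/L)$.

Combining these two bounds with \eqref{NX} and \eqref{Nq}, we arrive at
\[
\NN\leq\frac{C_1}M\,\NN+\frac{C_1M}L\,B,
\]
where $C_1\geq1$ is independent of $n$, $M$, and $L$. We fix $M:=2C_1$, which yields $[\p_\eps^\beta Z]_\nu\lec B/L$ for $|\beta|=n$. We then fix $L\geq L_0$ large, independently of $n$, and obtain $(\mathrm H_n)$.

Thus $(\mathrm H_n)$ holds for all $n$. Since $\tau(t,1/2)\geq e^{-MT}/4$ on $[0,T]$, the proposition follows from the Sobolev embedding on $Q_{1/2}$.\qed

\section{The general case}\label{sec3}

We return to the setting of Section~\ref{sec21}, where $U$ is only $C^2$ in space.

\begin{prop}[From $C^2$ to smoothness]\label{P02}
If $X(0),v(0)\in C^\infty(\overline{Q_2})$, then all spatial derivatives of $U$ exist and are continuous on $[0,T]\times\overline{Q_{1/4}}$.
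\end{prop}

We first deduce the main theorem, and then prove the proposition in Sections~\ref{sec32}--\ref{sec34}.

\subsection{Proof of Theorem~\ref{T01}}

Let $x_0$ be a $\GG^s$ point at time $0$. By Proposition~\ref{P02}, $U$ is smooth in space on $\overline{Q_{1/4}}$. If $s<\infty$, we dilate $Q_{1/4}$ to $Q_2$ and apply Proposition~\ref{P01}. The class $\GG^s$ is stable under composition and under inversion of diffeomorphisms. Composing with $X_0^{-1}$ thus gives \eqref{main}. For every $s\in[1,\infty]$, composing with $\eta(t)^{-1}$ then shows that $\eta(t,x_0)$ is a $\GG^s$ point at time $t$, and that $p(t)$ is of class $\GG^s$ near it.

For the converse, fix $t_1\in(0,T]$. Both \eqref{euler} and Definition~\ref{D} are preserved under the change $(t,u)\mapsto(t_1-t,-u)$, with the particles labeled by their positions at time $t_1$. We may thus apply the implication just proved to the reversed solution.\qed

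\subsection{Tangential frequency estimates}\label{sec32}

We multiply $U$ and $\omega$ by a cutoff in $y'$ which equals $1$ on $[-3/2,3/2]^{d-1}$ and is supported in $(-2,2)^{d-1}$. We keep the notation $U$, $\omega$, and $Z=DU$. These functions are now defined for all $y'\in\R^{d-1}$, and $Z$ is bounded and Lipschitz in $y$, uniformly in $t$. The equation $\p_tX=v$ and the boundary condition $q=0$ are preserved. The other equations in \eqref{sys} hold up to bounded continuous errors which vanish for $y'\in[-3/2,3/2]^{d-1}$.

Fix an even function $\varphi\in C_c^\infty(\R^{d-1})$ with $\varphi(\zeta)=1$ for $|\zeta|\leq1$ and $\varphi(\zeta)=0$ for $|\zeta|\geq2$. Below, $\lambda$ and $\lambda'$ range over $\{1,2,4,\dots\}$. Let $\Pi_\lambda$ be the Fourier multiplier in $y'$ with the symbol $1-\varphi(\zeta/\lambda)$, and set $\Delta_\lambda:=\Pi_\lambda-\Pi_{2\lambda}$. We fix an integer $k\geq1$ and let
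\[
\nu:=2k+1,\qquad z_\lambda:=[\Pi_\lambda Z]_\nu .
\]
From here on, the implicit constants may depend on $k$ and on the data, but not on $M$ or $\lambda$. As $Z$ is Lipschitz,
\begin{equation}\label{apriori}
z_\lambda\lec\|\Pi_\lambda Z\|_{L^\infty}\lec\lambda^{-1}.
\end{equation}

We call $\psi\in L^1(\R^{d-1})$ a kernel if all moments of $|\psi|$ are finite, and we write $\psi_\lambda:=\lambda^{d-1}\psi(\lambda\,\cdot)$. For the convolution in $y'$ with a fixed kernel, we have
\begin{equation}\label{conv}
[\psi_\lambda*f]_\nu\lec[f]_\nu+\lambda^{-\nu}\|f\|_{L^\infty}.
\end{equation}
Indeed, let $\mu:=\delta/(2\nu)$. The part of $\psi_\lambda$ in $\{|y'|\leq\mu\}$ is handled by \eqref{n1}. The rest has $L^1$ norm $O((\lambda\mu)^{-\nu})$, and $\tau/\mu\leq2\nu$.

\begin{lemma}[Bernstein inequalities]\label{L_be}
For $f\in\{X,v,q\}$, we have
\begin{align}
\lambda[\Pi_\lambda f]_\nu&\lec[\Pi_\lambda D'f]_\nu+\lambda^{-\nu},\label{be1}\\
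[\Pi_\lambda D'f]_\nu&\lec\sum_{\lambda'\geq\lambda}\lambda'[\Pi_{\lambda'}f]_\nu+\lambda^{1-\nu}.\label{be2}
\end{align}
\end{lemma}

\begin{proof}
We have $\lambda\Pi_\lambda f=\sum_{j<d}\psi^j_\lambda*\p_j\Pi_\lambda f$, where $\psi^j$ has the Fourier transform $-i\zeta_j|\zeta|^{-2}(1-\varphi(2\zeta))$. A dyadic decomposition gives $\psi^j=\sum_{\lambda'}(\lambda')^{-1}\widetilde\psi^j_{\lambda'}$ for a Schwartz function $\widetilde\psi^j$. Thus $\psi^j$ is a kernel, and \eqref{be1} follows from \eqref{conv}.

Next, $\Pi_\lambda D'f=\sum_{\lambda'\geq\lambda}D'\Delta_{\lambda'}f$, with uniform convergence by \eqref{apriori}. Also, $D'\Delta_{\lambda'}f=\lambda'\psi_{\lambda'}*\Delta_{\lambda'}f$ for a vector-valued Schwartz function $\psi$. Applying \eqref{conv} and summing gives \eqref{be2}.
\end{proof}

\begin{lemma}[Commutator estimate]\label{L_para}
Fix a power of two $\kappa\geq8d$. For $\lambda\geq\kappa$, we have
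\[
\bigl[\Pi_\lambda(P(Z))-P'(Z)\Pi_\lambda Z\bigr]_\nu\lec\lambda^{-1}z_{\lambda/\kappa}+\lambda^{-\nu}.
\]
\end{lemma}

\begin{proof}
Let $Y:=\Pi_{\lambda/\kappa}Z$. The spectrum of $Z-Y$ lies in $\{|\zeta|\leq2\lambda/\kappa\}$, and $P$ has degree at most $2d$. Hence $\Pi_\lambda(P(Z-Y))=0$ and $\Pi_\lambda Z=\Pi_\lambda Y$. By Taylor's formula and \eqref{apriori},
\[
P(Z)=P(Z-Y)+P'(Z)Y+F,\qquad\text{where }|F|\lec|Y|^2\lec\lambda^{-1}|Y| .
\]
Therefore,
\[
\Pi_\lambda(P(Z))-P'(Z)\Pi_\lambda Z=\bigl(\Pi_\lambda(P'(Z)Y)-P'(Z)\Pi_\lambda Y\bigr)+\Pi_\lambda F .
\]
The operator $1-\Pi_\lambda$ is a convolution with a rescaled Schwartz function, and $P'(Z)$ is Lipschitz. Thus the right-hand side is bounded pointwise by $C\lambda^{-1}(|Y|+\psi_\lambda*|Y|)$ for a kernel $\psi\geq0$. We conclude by \eqref{conv}.
\end{proof}

\subsection{Tangential regularity}\label{sec33}

Let $M\geq\kappa$ and $\lambda\geq M^4$. The function $W=\Pi_\lambda U$ solves \eqref{lin} on $Q_1$, and $\Pi_\lambda q=0$ on $\Sigma_1$. The corresponding $R$ consists of the commutator from Lemma~\ref{L_para}, of $\Pi_\lambda\omega$, and of $\Pi_\lambda$ applied to the cutoff errors. The last two contributions are $O(\lambda^{-\nu})$ on $Q_1$, since $\omega$ is smooth and the errors vanish within distance $1/2$ of $Q_1$. Hence
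\[
[R]_\nu\lec\lambda^{-1}z_{\lambda/\kappa}+\lambda^{-\nu}.
\]
Also, $\Pi_\lambda(X,DX,v)(0)=O(\lambda^{-\nu})$ uniformly, as the data are smooth. Set
\[
E_\lambda:=M^{-1}(z_\lambda+z_{\lambda/\kappa})+M\lambda^{-k},
\]
so that $[R]_\nu\leq\lambda M^{-1}[R]_\nu\lec E_\lambda$.

By \eqref{n3}, we have $[\Pi_\lambda DX]_\nu\lec E_\lambda$. For the pressure, we separate the cases $\tau\geq\lambda^{-1/2}$ and $\tau<\lambda^{-1/2}$, and then use \eqref{be1}, to get
\[
[\Pi_\lambda q]_{\nu-1}\lec\lambda^{1/2}[\Pi_\lambda q]_\nu+\lambda^{-k}\lec\lambda^{-1/2}z_\lambda+\lambda^{-k}.
\]
Since $M\lambda^{-1/2}\leq M^{-1}$, Lemma~\ref{L_pr} gives $[\Pi_\lambda Dq]_\nu\lec E_\lambda$. Next, Lemma~\ref{L_en} and \eqref{be1} yield
\[
\lambda[\Pi_\lambda v]_\nu\lec\lambda^{1-\nu}+[\Pi_\lambda D'X]_\nu+[\Pi_\lambda D'q]_\nu+\lambda M^{-1}[R]_\nu\lec E_\lambda .
\]
By \eqref{be2}, we get $[\Pi_\lambda D'v]_\nu\lec\sum_{\lambda'\geq\lambda}E_{\lambda'}$, and Lemma~\ref{L_no} gives the same bound for $\Pi_\lambda\p_dv$. Altogether,
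\begin{equation}\label{rec}
z_\lambda\lec\frac1M\sum_{\lambda'\geq\lambda/\kappa}z_{\lambda'}+M\lambda^{-k}\qquad\text{for }\lambda\geq M^4 .
\end{equation}

For $\Lambda\geq1$, let $\varpi(\lambda):=\min\{\lambda^k,\Lambda\lambda\}$ and $S:=\sup_\lambda\varpi(\lambda)z_\lambda$. Then $S$ is finite by \eqref{apriori}. Since $\varpi(\lambda)/\lambda$ is nondecreasing and $\varpi(\lambda)/\lambda^k$ is nonincreasing, we have $\sum_{\lambda'\geq\lambda/\kappa}\varpi(\lambda)/\varpi(\lambda')\lec1$, uniformly in $\Lambda$. We use \eqref{rec} for $\lambda\geq M^4$ and \eqref{apriori} for $\lambda<M^4$, and obtain
\[
S\lec M^{-1}S+M^{4k}.
\]
We fix $M$ large, depending on $k$, absorb the first term, and let $\Lambda\to\infty$. This shows that
\[
\sup_{t\in[0,T]}\|\Pi_\lambda Z(t)\|_{1/2}\leq C_k\lambda^{-k}\qquad\text{for every }k\geq1 .
\]

The functions $\Pi_\lambda Z$ are bounded in $W^{1,\infty}$. By interpolation, $\Delta_\lambda Z$ decays faster than any power of $\lambda$, uniformly on $[0,T]\times Q_{1/2}$. For tangential $\beta$, we have $\p^\beta\Delta_\lambda Z=\lambda^{|\beta|}\psi_\lambda*\Delta_\lambda Z$ with a Schwartz function $\psi$. Hence $\p^\beta\Delta_\lambda Z$ has the same decay on $[0,T]\times\overline{Q_{1/4}}$. Since $Z=(1-\Pi_1)Z+\sum_\lambda\Delta_\lambda Z$, all tangential derivatives of $Z$ are continuous on $[0,T]\times\overline{Q_{1/4}}$.

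\subsection{Normal regularity}\label{sec34}

Let $\cA_m$ be the set of functions $f$ such that $\p^\beta f$ is continuous on $[0,T]\times\overline{Q_{1/4}}$ whenever $\beta_d\leq m$. It is an algebra, and it is stable under $D'$ and under composition with smooth functions. We have shown that $Z\in\cA_0$. Assume that $Z\in\cA_m$. Then $U\in\cA_{m+1}$, and so $D'U\in\cA_{m+1}$. It remains to treat $\p_dU$.

The fourth and fifth equations in \eqref{sys} give
\[
A^d_i\p_dv^i=-\sum_{j<d}A^j_i\p_jv^i,\qquad\p_lX\cdot\p_dv=\omega^{dl}+\p_lv\cdot\p_dX\quad(l<d).
\]
The matrix of this linear system for $\p_dv$ depends only on $D'X$, and it is invertible, as noted in the proof of Lemma~\ref{L_no}. For $j<d$, the coefficient $A^j_i$ is linear in $\p_dX$. Therefore,
\[
\p_t(\p_dX)=\p_dv=F_1\,\p_dX+F_0,\qquad\text{where }F_0,F_1\in\cA_{m+1}.
\]
This is a linear ordinary differential equation with a smooth initial value, and its Picard iterates converge uniformly together with all derivatives $\p^\beta$ with $\beta_d\leq m+1$. Hence $\p_dX\in\cA_{m+1}$, and then $\p_dv\in\cA_{m+1}$.

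Finally, $\p_dP_4^d=-\sum_{j<d}\p_jP_4^j-P_5\in\cA_m$, so that $P_4^d\in\cA_{m+1}$. Consequently,
\[
\p_dq=\frac1{G^{dd}}\Bigl(P_4^d-\sum_{l<d}G^{dl}\p_lq\Bigr)\in\cA_{m+1}.
\]
Thus $Z\in\cA_{m+1}$, and Proposition~\ref{P02} follows by induction.\qed

\section{Persistence on the Sobolev lifespan}\label{sec4}

In this section, we prove Theorem~\ref{T02}. Following \cite{IPTT}, let $\mathbf H^\sigma$ be the set of pairs $(u,\Gamma)$ such that $\Gamma\in H^\sigma$ bounds a bounded connected domain $\Omega$, the field $u\in H^\sigma(\Omega)$ is divergence-free, and \eqref{taylor} holds. We use two results stated in \cite[Section~1.3]{IPTT}. Both apply to surfaces in a fixed collar, that is, in a small $C^{1,\varepsilon}$ neighborhood of a smooth closed hypersurface.

(a) For every $\sigma>d/2+1$ and all data in $\mathbf H^\sigma$, there is a unique solution in $C([0,T];\mathbf H^\sigma)$, where $T>0$ depends only on the $\mathbf H^\sigma$ norm of the data and on the lower bound in \eqref{taylor}.

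(b) For every integer $k>d/2+1$, there is an energy $E^k\approx\|(u,\Gamma)\|_{\mathbf H^k}^2$ such that $\frac d{dt}E^k\leq CE^k$ along solutions. The constants are controlled by the $\mathbf H^\sigma$ norm and the lower bound in \eqref{taylor}.

Fix $T<T_*$. On $[0,T]$, the $\mathbf H^\sigma$ norm is bounded and $a$ is bounded from below. Also, $[0,T]$ is covered by finitely many intervals on each of which $\Gamma(t)$ stays in one collar. The data belong to every $\mathbf H^k$, so (a), (b), and Gronwall's inequality show that the solution belongs to $C([0,T];\mathbf H^k)$ for every $k$.

Let $D_t:=\p_t+u\cdot\na$, with all derivatives now Eulerian. The functions $p$ and $D_tp$ vanish on $\Gamma(t)$ and satisfy
\[
\Delta p=-\operatorname{tr}(\na u)^2,\qquad\Delta D_tp=2\operatorname{tr}(\na u)^3+4\,\p_iu_j\,\p_i\p_jp+\Delta u\cdot\na p .
\]
Hence they are bounded in every $H^k(\Omega(t))$ on $[0,T]$. It follows that all spatial derivatives of $\eta$, $u\circ\eta$, and $p\circ\eta$ are bounded and Lipschitz in time. In particular, $a\circ\eta=|\na p|\circ\eta$ is Lipschitz in time on $\Gamma(0)$. The solution is thus classical near the trajectory of every $x_0\in\overline{\Omega(0)}$. We apply Theorem~\ref{T01} at each such point, and conclude by the compactness of $\overline{\Omega(0)}$.\qed

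\end{document}
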